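# Isoperimetric comparison from scalar curvature in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a lower bound on scalar curvature controls isoperimetry at a definite scale in every dimension. If a Riemannian $n$-manifold has almost non-negative scalar curvature and large Urysohn $(n-1)$-width at scale $r$, then it contains a domain of at most the volume of a Euclidean ball of radius $r$ whose ratio of perimeter to volume is, up to a small error, at most that of the ball. The constants depend only on $n$ and the error allowed. In particular, the isoperimetric profile of a non-collapsed, uniformly contractible manifold with non-negative scalar curvature is at most Euclidean, and its isoperimetric mass is non-negative. We assume neither asymptotic flatness, nor a spin structure, nor any further curvature bound.

## 1. Introduction

In this paper we prove a sharp Euclidean upper bound for the isoperimetric ratio under a lower bound on scalar curvature, with no assumption at infinity.

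H. Bray [4] determined the isoperimetric surfaces of Schwarzschild, and G. Huisken [11] proposed to define mass by the amount by which large regions beat the Euclidean isoperimetric inequality. M. Eichmair and J. Metzger [7] identified the large isoperimetric regions of initial data sets asymptotic to Schwarzschild. Their theorem was extended to general asymptotically flat ends by O. Chodosh, M. Eichmair, Y. Shi, and H. Yu [5] in dimension three, and by H. Yu [26] in higher dimensions. These results support the principle that non-negative energy density makes it cheaper to enclose volume. In each of them, the comparison takes place in an end that is assumed to be nearly Euclidean.

It is natural to ask whether the principle holds without such an end. For non-negative Ricci curvature it does, by comparison with geodesic balls [16]. In dimension three, Y. Shi [24] obtained the Euclidean upper bound from the inverse mean curvature flow of G. Huisken and T. Ilmanen [12]. That flow has since been used under weaker hypotheses at infinity and for continuous metrics [1, 3, 25]. The method rests on the Gauss–Bonnet theorem. In higher dimensions, as far as we know, the sharp bound has been available only where the metric is already close to Euclidean.

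Some largeness is necessary. For $n\ge4$, the product of $\mathbb H^{n-2}$ with a small $2$-sphere has positive scalar curvature and satisfies a linear isoperimetric inequality. We show that such a loss of dimension is the only obstruction.

For a compact subset $A$ of a Riemannian $n$-manifold $M$, let $\mathrm w(A)$ be its Urysohn $(n-1)$-width. This is the infimum of the numbers $D$ such that $A$ has a finite relatively open cover by sets of diameter at most $D$ in which no point lies in more than $n$ members. Put $\mathrm w(M)=\sup_A\mathrm w(A)$. Let $\omega$ be the volume of the unit ball of $\mathbb R^n$. A *domain* is a non-empty, relatively compact open set with smooth boundary, possibly disconnected.

**Theorem 1.1.** *For every $n\ge3$ and $\delta\in(0,1)$ there is $\varepsilon>0$ with the following property. Let $(M,g)$ be a connected complete Riemannian $n$-manifold, $r>0$, $A\subset M$ compact, and $U$ the open $r$-neighborhood of $A$. Assume that*
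$$R_g\ge-\varepsilon r^{-2}\ \text{ on } U\qquad\text{and}\qquad \mathrm w(A)\ge r/\varepsilon .$$
*Then there is a domain $\Omega\subset U$ for which one of the following holds:*

*(i) $(1-\delta)\,\omega r^n\le|\Omega|\le\omega r^n$ and $|\partial\Omega|\le(1+\delta)\,n\omega r^{n-1}$;*

*(ii) $|\Omega|\le\omega r^n$ and $|\partial\Omega|\le\delta\,|\Omega|/r$.*

Euclidean space shows that the constants in (i) are sharp. Alternative (ii) describes an almost closed piece of $M$, whose ratio is far better than the Euclidean one. Let
$$I(v)=\inf\{|\partial\Omega|:|\Omega|=v\},\qquad \mathsf h(v)=\inf\{|\partial\Omega|/|\Omega|:|\Omega|\le v\},\qquad I_0(v)=n\omega^{1/n}v^{(n-1)/n}.$$
The isoperimetric mass $m_{\rm iso}$ is the supremum, over exhaustions by domains, of the upper limit of $2(|\Omega|-\omega\varrho^n)/(n\omega\varrho^2)$, where $|\partial\Omega|=n\omega\varrho^{n-1}$.

**Corollary 1.2.** *Let $(M,g)$ be connected and complete, with $n\ge3$, $R_g\ge0$, and $\mathrm w(M)=\infty$.*

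*(a) $\mathsf h(v)\le I_0(v)/v$ for every $v>0$.*

*(b) If $\mathsf h(v)>0$, then $I(v)\le I_0(v)$.*

*(c) If $\mathsf h(v)>0$ for every $v$, then $m_{\rm iso}\ge0$.*

We call $M$ *non-collapsed* if $\mathsf h(v)>0$ for every $v$. This holds, for instance, if $M$ satisfies a Euclidean isoperimetric inequality with some positive constant. The width is infinite if $M$ is uniformly contractible, or has a proper Lipschitz map to $\mathbb R^n$ of non-zero degree, or has an asymptotically flat end; cf. [9]. Thus every metric on $\mathbb R^n$ that is bi-Lipschitz to the Euclidean one and has $R_g\ge0$ satisfies $I\le I_0$. Theorem 1.1 also applies to the universal cover of every closed aspherical manifold with $R_g\ge-1$, for all $r$ below a constant depending only on $n$ and $\delta$.

We do not characterize equality, and we do not prove a sharp comparison with hyperbolic space or the sphere.

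The proof enlarges the metric so as to make a weighted scalar curvature almost as large as possible. If it becomes uniformly positive, the width is small. Otherwise, the resulting metrics satisfy Bochner's inequality in a weak sense, and the heat flow on them satisfies an averaged Li–Yau inequality. The domain is a superlevel set of a solution of this flow.

Several ingredients come from elsewhere. That a metric whose scalar curvature cannot be improved should be Ricci-flat is an argument of J.-P. Bourguignon; we use it with G. Perelman's functional [21]. Stretching along a graph to gain scalar curvature goes back to R. Schoen and S.-T. Yau [23]. Its measure-preserving form is developed in preprints of OpenAI [17, 18, 19]. In [19] it is combined with partitions of unity and an entropy estimate to bound simplicial volume. We use the main theorem of [18] once, in Appendix B. The semigroup computations follow D. Bakry and M. Ledoux, see [2], and P. Li and S.-T. Yau [15]. Trace bounds for heat kernel Fisher information are used in [14] under non-negative Ricci curvature. What is new here is the Bochner inequality for almost maximal metrics and its conversion into a sharp bound on perimeter.

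### Structure of this paper

In Section 2 we fix notation and pass to a closed manifold. In Section 3 we construct almost maximal metrics. Section 4 contains their Bochner inequality, and Section 5 the estimates for their heat flows. We prove the main results in Section 6. Appendix A contains a curvature computation and Appendix B the width estimate.

## 2. Definitions and notation

Let $h$ be a metric and $m=e^{-\phi}dV_h$ a smooth positive measure on a closed manifold. We write $\operatorname{div}X=\operatorname{div}_hX-X\phi$ and $\Delta=\operatorname{div}\nabla$ for the weighted operators. Unweighted operators carry a subscript. Put
$$S(h,m)=R_h+2\Delta_h\phi-|d\phi|^2,\qquad F(h,m)=\int S(h,m)\,dm=\int(R_h+|d\phi|^2)\,dm .$$
Integration by parts and the conformal change of scalar curvature give
$$F(h,u^2m)=\int\big(S(h,m)u^2+4|du|^2\big)\,dm,\tag{2.1}$$
$$F(e^{2z}h,e^{2z}m)=F(h,m)-\int\big(2\langle dz,d\phi\rangle+(n-2)|dz|^2\big)\,dm .\tag{2.2}$$

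A vector field is *admissible* if it has the form $q\nabla f$ with $q\ge0$ and $f$ smooth. We write $\operatorname{tr}(\nabla X)^2=\nabla_iX^j\nabla_jX^i$.

**Lemma 2.1.** *Let $X$ be admissible with $|X|\le\frac12$, and let $h_X=h+(1-|X|^2)^{-1}X^\flat\otimes X^\flat$. Then*
$$F(h_X,m)-F(h,m)=\int\big(\operatorname{tr}(\nabla X)^2-(\operatorname{div}X)^2+E(X)\big)\,dm,$$
*where $E(X)$ is independent of $m$ and $|E(X)|\le C|X|^2|\nabla X|^2$. If $X=c\nabla f/W$ with $W=(1+L^{-2}|\nabla f|^2)^{1/2}$ and constants $c,L>0$, then*
$$\operatorname{tr}(\nabla X)^2\ge c^2W^{-6}|\nabla^2f|^2,\qquad E(X)\ge-2|X|^2\operatorname{tr}(\nabla X)^2 .$$

The proof is in Appendix A.

We now describe the setting of Sections 3 to 6. Scale so that $r=1$. Let $0<\kappa\le\frac14$, and assume that $R_g\ge-\kappa^2$ on $U$. By doubling a large domain, regard $U$ as an open subset of a closed connected Riemannian manifold $(N,g)$, with volume measure $dV$.

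Choose a smooth $\xi:N\to[0,1]$ supported in $U$, equal to $1$ near $A$, and with $|d\xi|_g\le3$. Choose a smooth $Q\ge0$ that vanishes near $A$ and satisfies
$$Q\ge1\ \text{ on }\{\xi\ne1\},\qquad R_g+Q/2\ge-\kappa^2\ \text{ on }N .$$
Our standing assumption is the following.

$(\ast)$ *For every metric $h\ge g$ on $N$ there is a smooth positive probability measure $m$ with $F(h,m)+\int Q\,dm\le\kappa^2$.*

**Lemma 2.2.** *If $(\ast)$ fails, then $\mathrm w(A)\le C(n)/\kappa$.*

The proof is in Appendix B. For a pair $(h,m)$ with $h\ge g$ we write
$$\rho=\frac{dm}{dV},\qquad J=\log\frac{dV_h}{dV}\ge0,\qquad\text{so that}\quad \phi=J-\log\rho,\quad h\le e^{2J}g .$$
Norms without a subscript refer to $h$.

## 3. Almost maximal metrics

**Proposition 3.1.** *There are metrics $h_j\ge g$, smooth positive probability measures $m_j$, and numbers $0<\mu_j\le\kappa$ and $0<a_j\le\mu_j/j$ with the following properties for large $j$. We omit the index.*

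*(i) There is a smooth $\vartheta:N\to[0,1]$ supported in $U$ such that $\vartheta^2h\le g$ and*
$$\int\big(1-\vartheta+|d\vartheta|^2+|d\log\rho|^2+\vartheta^2|d\phi|^2\big)\,dm\le C(n)\kappa .\tag{3.1}$$

*(ii) For every metric $h'$ with $h\le h'\le e^ah$ there is a smooth $u>0$ with $\int u^2dm=1$ and*
$$\mathcal N(u)+F(h',u^2m)-F(h,u^2m)\le\kappa\int u^2\log\frac{dV_{h'}}{dV_h}\,dm+\frac aj,\tag{3.2}$$
*where $\mathcal N(u)=\int\big(2|du|^2+\mu(u-1)^2\big)\,dm$.*

*Proof.* For probability measures $m$, let $\operatorname{Ent}(m)=\int\log(|N|\rho)\,dm\ge0$. The logarithmic Sobolev inequality of $(N,g)$ allows us to choose $\mu\in(0,\kappa]$ so that
$$\mu\operatorname{Ent}(m)\le\tfrac\kappa2\int|d\log\rho|^2dm\qquad\text{whenever } g\le h\le e^jg .$$
For $\tau\in[0,1]$, put $\sigma_\tau=\kappa(1-\tau/2)$ and
$$\mathcal P(h,m)=\int\big(J+Q+|d\log\rho|^2\big)dm,\qquad \mathcal E_\tau=F+\int Q\,dm+\mu\operatorname{Ent}-\sigma_\tau\mathcal P .$$

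By (2.1), $F(h,m)=\int(S(h,dV)+|d\log\rho|^2)\,dm$. As a function of $\sqrt\rho$, the functional $\mathcal E_\tau(h,\cdot)$ is therefore a Schrödinger energy plus an entropy term. It has a smooth positive minimizer $m$, by the standard argument of [22]. The Euler–Lagrange equation gives, for every probability measure $u^2m$,
$$\mathcal E_\tau(h,u^2m)-\mathcal E_\tau(h,m)=\int\big(4(1-\sigma_\tau)|du|^2+\mu u^2\log u^2\big)dm\ge\mathcal N(u).\tag{3.3}$$

Define
$$\Lambda(\tau)=\sup_{g\le h\le e^{j\tau}g}\ \min_m\ \mathcal E_\tau(h,m).$$
Taking $h=g$ shows that $\Lambda\ge-\kappa^2$. Assumption $(\ast)$ and the choice of $\mu$ show that $\Lambda\le\kappa^2$.

Let $\theta$ be the reciprocal of an integer so large that $a:=j\theta\le\mu/j$. By the pigeonhole principle, some $\tau\in[0,1-\theta]$ satisfies $\Lambda(\tau+\theta)-\Lambda(\tau)\le2\kappa^2\theta$. Abbreviate $\mathcal E=\mathcal E_{\tau+\theta}$, $\sigma=\sigma_{\tau+\theta}$, and $\Lambda=\Lambda(\tau+\theta)$. Choose $h$ with $g\le h\le e^{j\tau}g$ and
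$$\min\mathcal E_\tau(h,\cdot)\ge\Lambda-3\kappa^2\theta,\tag{3.4}$$
and let $m$ minimize $\mathcal E(h,\cdot)$. Since $\mathcal E=\mathcal E_\tau+\frac12\kappa\theta\,\mathcal P$ and $\mathcal E(h,m)\le\Lambda$, we obtain
$$\mathcal P(h,m)\le6\kappa,\qquad\mathcal E(h,m)\ge\Lambda-3\kappa^2\theta .\tag{3.5}$$

If $h\le h'\le e^ah$, then $h'$ competes in the definition of $\Lambda$. Hence $\mathcal E(h',u^2m)\le\Lambda$ for some $u$. Enlarging the metric decreases the gradient term in $\mathcal P$. Thus (3.3) and (3.5) give (3.2).

To prove (i), let $y=e^{-J}$, $b=\kappa\theta/32$, and $z=by$. There is a probability measure $m'$ with $\mathcal E(e^{2z}h,m')\le\Lambda$. Write $m'=Ze^{2z}\tilde m$, where $\tilde m=u^2m=\tilde\rho\,dV$ is a probability measure and $Z\in[e^{-2b},1]$ is a constant. By (2.2), with $d\tilde\phi=-dy/y-d\log\tilde\rho$,
$$\begin{aligned}Z^{-1}\mathcal E(e^{2z}h,m')={}&F(h,\tilde m)+\int\Big(2b\frac{|dy|^2}y+2b\langle dy,d\log\tilde\rho\rangle-(n-2)b^2|dy|^2\Big)d\tilde m\\&+\int e^{2z}\big((1-\sigma)Q-\sigma(J+nz)+\mu\log(|N|Ze^{2z}\tilde\rho)\big)d\tilde m\\&-\sigma\int|d\log\tilde\rho+2b\,dy|^2d\tilde m .\end{aligned}$$
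Use $yJ\le1$ and $x\log x\ge-1$. For small $b$, the right side is at least
$$\mathcal E(h,\tilde m)-8b\,\mathcal P(h,\tilde m)+b\int|dy|^2d\tilde m-Cb\kappa .$$
The first two terms add up to $\frac12\mathcal E(h,\tilde m)+\frac12\mathcal E_\tau(h,\tilde m)$. By (3.3), (3.4), and (3.5), this is at least $\Lambda-3\kappa^2\theta+\frac12\mathcal N(u)$. Since $|\Lambda|\le\kappa^2$, it follows that
$$\tfrac12\mathcal N(u)+b\int u^2|dy|^2dm\le Cb\kappa .$$
In particular $\int(|du|^2+(u-1)^2)\,dm\to0$ as $j\to\infty$.

Fix a smooth function $\beta$ on $[0,\infty)$ with $0\le\beta(x)\le\min(1,2x)$ and $\beta=1$ on $[1,\infty)$. Put $\vartheta=\xi\,\beta(u)\,y$. Then (3.1) follows from the last estimate, from (3.5), and from $1-\xi+|d\xi|^2\le10Q$. ∎

## 4. Bochner's inequality

In this section all functions and vector fields are sequences indexed by $j$. Integrals and $L^p$ norms refer to $m_j$. Bounds are uniform in $j$, and $o(1)$ refers to $j\to\infty$.

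Let $X$ be admissible with $|X|\le L$, and put $b=a/(4L^2)$. Apply (3.2) to $h_{\sqrt bX}$, and apply Lemma 2.1 with the measure $u^2m$. This gives functions $u$ with $\int u^2=1$ and
$$\frac{\mathcal N(u)}b+\int u^2\Big(\operatorname{tr}(\nabla X)^2+\frac{E(\sqrt bX)}b\Big)\le\int\Big((u\operatorname{div}X+2Xu)^2+\kappa u^2|X|^2\Big)+o(1).\tag{4.1}$$
Note that $b\to0$ and $b/\mu\to0$.

We first show that $u$ can be replaced by a cutoff function that costs nothing in the limit.

**Lemma 4.1.** *Let $X$ be admissible and bounded, with $\|\nabla X\|_2+\|\operatorname{div}X\|_2$ bounded. There are functions $0<\psi\le1$ with $\|1-\psi\|_2\to0$ such that*
$$\int\psi^2\big(\operatorname{tr}(\nabla X)^2-(\operatorname{div}X)^2-\kappa|X|^2\big)\le o(1).$$

*Proof.* Let $p=1+|\nabla X|^2+(\operatorname{div}X)^2$ and $\gamma=\sqrt{b\mu}$. Let $\psi$ solve
$$-\Delta\psi+\gamma p\,\psi=\mu(1-\psi).$$
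Then $0<\psi\le1$. The function $\psi$ minimizes $\int(|d\psi|^2+\gamma p\psi^2+\mu(1-\psi)^2)$. Comparison with the constant $1$ gives $\|d\psi\|_2+\|1-\psi\|_2\to0$.

Apply (4.1) to $\tilde X=\psi X$, and put $v=u-1$. Testing the equation for $\psi$ with $\psi v^2$ gives
$$\int v^2\big(\gamma p\psi^2+\tfrac12|d\psi|^2\big)\le\mathcal N(u).$$
Let $\tilde p=|\tilde X|^2+|\nabla\tilde X|^2+(\operatorname{div}\tilde X)^2$ and $\mathcal Y=\mathcal N(u)/b$. Since $\tilde p\le C(p\psi^2+|d\psi|^2)$ and $b/\gamma\to0$, we have
$$\int\tilde p\le C,\qquad\int v^2\tilde p+\int|du|^2=o(1)\,\mathcal Y .$$
Hence deleting $E$ and the terms containing $du$ from (4.1), and replacing $u^2$ by $1$, costs $o(1)(1+\mathcal Y)$. The term $\mathcal Y$ on the left absorbs $o(1)\mathcal Y$. Therefore
$$\int\big(\operatorname{tr}(\nabla\tilde X)^2-(\operatorname{div}\tilde X)^2-\kappa|\tilde X|^2\big)\le o(1).$$
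The terms in which $\psi$ is differentiated are $o(1)$, because $X$ is bounded. ∎

Call a bounded sequence of smooth functions $f$ *tame* if $\|\Delta f-f^\sharp\|_1\to0$ for some bounded sequence $f^\sharp$. Call it *regular* if $\Delta f$ itself is bounded. In both cases $\|\nabla f\|_2$ is bounded.

**Lemma 4.2.** *Let $f$ be tame. There is a constant $C$ with the following property. For every $\epsilon>0$ there is $L$ such that, for large $j$, some admissible $Y$ satisfies*
$$|Y|\le L,\qquad\|Y\|_4+\|\nabla Y\|_2\le C,\qquad\|Y-\nabla f\|_2+\|\operatorname{div}Y-f^\sharp\|_2+\|dY^\flat\|_2\le\epsilon .$$

*Proof.* We may assume that $f^\sharp$ is smooth. Let $k$ be a large integer and $L=2^{3k}$. Solve
$$\operatorname{div}Z=\bar f-f+f^\sharp,\qquad Z=\frac{\nabla\bar f}W,\qquad W=(1+L^{-2}s^2)^{1/2},\qquad s=|\nabla\bar f| .$$
For each $j$, the continuity method gives a smooth solution. Indeed, the maximum principle bounds $|\bar f|$ by $\sup|f-f^\sharp|$. At a maximum of $s$, the identity
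$$Z(\operatorname{div}Z)=\operatorname{div}(\nabla_ZZ)-\operatorname{tr}(\nabla Z)^2-(\operatorname{Ric}+\nabla^2\phi)(Z,Z)$$
gives $Z(\operatorname{div}Z)\le C_jL^2$, which bounds $s$.

Below, $C$ is independent of $j$ and $k$. The functions $\bar f$ and $\operatorname{div}Z$ are bounded by $C$, and
$$\int|Z|^2\le-\int\bar f\operatorname{div}Z\le C .$$
Apply (4.1) to $Z$. By Lemma 2.1, the integrand on the left is at least $\frac12u^2W^{-6}|\nabla^2\bar f|^2$ for large $j$. For fixed $L$, we first obtain $\mathcal N(u)=O(b)$. Hence $\|du\|_2+\|u-1\|_2\to0$, and then
$$\int u^2W^{-6}|\nabla^2\bar f|^2\le C .$$
Consequently, some $t\in\{2^k,2^{k+1},\dots,2^{2k-1}\}$ satisfies
$$\int_{\{t\le s\le2t\}}u^2|\nabla^2\bar f|^2\le C/k .$$

Let $\eta=\eta_0(s/t)\beta(u)$, where $\eta_0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and $\beta$ is as in Section 3. Put $Y=\eta Z$. Write $\approx$ for equality up to a term whose $L^2$ norm tends to zero as $j\to\infty$ and then $k\to\infty$.

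We have $m\{s\ge t\}\le C/t^2$, so $\eta\approx1$. By the choice of $t$, $(1+s)|d\eta|\approx0$. On the support of $\eta$ we have $s^2/L^2\le2^{-2k}$. Moreover, $\|\eta\nabla^2\bar f\|_2\le C$. It follows that
$$\nabla Y\approx\eta\nabla^2\bar f,\qquad\operatorname{div}Y\approx\bar f-f+f^\sharp,\qquad\nabla(\eta\bar f)\approx Y,\qquad\eta\bar f\approx\bar f .$$
In particular, $\|\nabla Y\|_2\le C$ and $dY^\flat\approx0$. Insert these relations into
$$\int\langle\nabla f-Y,\nabla(f-\eta\bar f)\rangle=-\int(\Delta f-\operatorname{div}Y)(f-\eta\bar f).$$
In the limit, the left side is $\|\nabla f-Y\|_2^2$ and the right side is $-\|f-\bar f\|_2^2$. Thus $Y\approx\nabla f$ and $\operatorname{div}Y\approx f^\sharp$. Finally,
$$\int|Y|^4\le\int|Y|^2\langle Y,\nabla\bar f\rangle=-\int\bar f\operatorname{div}(|Y|^2Y)\le C\|Y\|_4^2 .\qquad∎$$

For tame $f$ and $\zeta$, put
$$B(f,\zeta)=\int\Big(\tfrac12\zeta^\sharp|\nabla f|^2+\zeta(f^\sharp)^2+f^\sharp\langle\nabla\zeta,\nabla f\rangle\Big).$$
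With $\Delta$ in place of $\sharp$, this equals $\int\zeta\,\Gamma_2(f)$, where $\Gamma_2(f)=\frac12\Delta|\nabla f|^2-\langle\nabla f,\nabla\Delta f\rangle$.

**Proposition 4.3.** *Let $f$ and $\zeta\ge0$ be tame. Let $\alpha$ be bounded, with $\|\alpha\,d\phi\|_2$ bounded. Then*
$$B(f,\zeta)+\kappa\int\zeta|\nabla f|^2\ge\int\zeta\Big(2\alpha\big(f^\sharp+\langle\nabla\phi,\nabla f\rangle\big)-n\alpha^2\Big)-o(1).$$

*Proof.* By adding a small constant, we may assume that $\zeta$ has a positive lower bound. Take $Y$ and $L$ from Lemma 4.2. Apply that lemma also to $\zeta$, with tolerance $\epsilon/L$. It shows that $|\nabla\zeta||Y|$ is bounded in $L^2$ independently of $\epsilon$, and lies within $\epsilon$ in $L^2$ of a bounded sequence.

Lemma 4.1 applied to $\sqrt\zeta\,Y$ gives
$$\int\psi^2\Big(\zeta\operatorname{tr}(\nabla Y)^2-\zeta(\operatorname{div}Y)^2+\langle\nabla\zeta,\nabla_YY-(\operatorname{div}Y)Y\rangle-\kappa\zeta|Y|^2\Big)\le o(1).$$
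Pointwise, we have
$$\operatorname{tr}(\nabla Y)^2\ge2\alpha(\operatorname{div}Y+Y\phi)-n\alpha^2-C|dY^\flat|^2,\qquad\big|\nabla_YY-\tfrac12\nabla|Y|^2\big|\le C|Y||dY^\flat| .$$
After inserting these, we may replace $\psi$ by $1$ with error $C\epsilon+o(1)$. Moreover,
$$\int\langle\nabla\zeta,\nabla|Y|^2\rangle=-\int\zeta^\sharp|Y|^2+o(1),$$
since $Y$ is bounded. Replacing $Y$ by $\nabla f$ and $\operatorname{div}Y$ by $f^\sharp$ costs another $C\epsilon$. Let $\epsilon\to0$. ∎

## 5. Estimates for the heat flow

We keep the conventions of Section 4. Let $P_t=e^{t\Delta}$ and $\mathcal R_\epsilon=(1-\epsilon\Delta)^{-1}$. These operators are symmetric and Markov. The operator $\mathcal R_\epsilon$ takes bounded sequences to regular ones, and $P_t$ preserves regularity uniformly in $t$.

Call a sequence $G$ *approximable* if it can be approximated arbitrarily well in $L^1$, for large $j$, by sequences bounded in $H^1$. In that case
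$$\lim_{\epsilon\to0}\ \limsup_j\ \|\mathcal R_\epsilon G-G\|_1=0 .\tag{5.1}$$
Lemma 4.2 shows that $|\nabla f|^2$ is approximable when $f$ is regular. So is $|\nabla f|^2/f$, if $f$ also has a positive lower bound.

**Lemma 5.1.** *If $f$ is bounded and $0<t\le1/(2\kappa)$, then*
$$\big\|\big(t|\nabla P_tf|^2-P_t(f^2)\big)_+\big\|_1\to0 .$$

*Proof.* Suppose first that $f$ is regular. For $0\le\zeta\le1$, put $f_s=P_sf$ and $\zeta_s=P_{t-s}\mathcal R_\epsilon\zeta$. Proposition 4.3 with $\alpha=0$ gives
$$\frac d{ds}\int\zeta_s\big(f_s^2+s|\nabla f_s|^2\big)=-\int\zeta_s\big(|\nabla f_s|^2+2s\Gamma_2(f_s)\big)\le o(1).$$
The derivative is uniformly bounded, so we may integrate by Fatou's lemma. This gives
$$\int\zeta\,\mathcal R_\epsilon\big(t|\nabla P_tf|^2-P_t(f^2)\big)\le o(1).$$
Use (5.1) and take the supremum over $\zeta$.

For general $f$, apply this to $\mathcal R_\epsilon f$ and use $(\mathcal R_\epsilon f)^2\le\mathcal R_\epsilon(f^2)$. By the spectral theorem, $P_t\mathcal R_\epsilon\to P_t$ as operators from $L^2$ to $H^1$, uniformly in $j$. ∎

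Let $(p_i)$ be a finite smooth partition of unity whose members have a positive lower bound. The number of members and the bound are independent of $j$. Put $K_i=P_tp_i$. Then, for $0<t\le1/(2\kappa)$,
$$\Big\|\Big(\sum_i\frac{|\nabla K_i|^2}{K_i}-\frac{2n}t\Big)_+\Big\|_1\to0 .\tag{5.2}$$
To see this, apply Lemma 5.1 to $\sum c_ip_i$. Up to an error tending to zero in $L^1$, it gives $t|\sum c_i\nabla K_i|^2\le\sum c_i^2K_i$. A sufficiently fine finite net of vectors $c$ gives the inequality for all $c$ at once, with an extra factor $2$. The quadratic form on the left has rank at most $n$, so taking the trace proves (5.2). It follows that $\sum|\nabla K_i|\le\sqrt{2n/t}$, up to an error tending to zero in $L^2$.

The next estimate has the sharp constant $n/2$. Its error is integrable at $t=0$, which will allow us to start the flow at an arbitrarily small scale.

**Proposition 5.2.** *For $0<t\le1/(2\kappa)$,*
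$$\limsup_j\ \sum_i\int_{\{\vartheta>1/2\}}K_i\Big(-\Delta\log K_i-\frac n{2t}\Big)_+\le C(n)\sqrt{\kappa/t} .$$

*Proof.* We may assume that the $p_i$ are regular. Indeed, replace them by $\mathcal R_\epsilon p_i$ and let $\epsilon\to0$. By the spectral theorem and Lemma 5.1, the integrands $|\nabla K_i|^2/K_i-\Delta K_i-nK_i/2t$ then converge in $L^1$ after taking the upper limit in $j$.

Let $\psi_i$ be smooth with $0\le\psi_i\le1_{\{\vartheta>1/2\}}$. For $\epsilon\le t$ and $0<s<t$, put
$$\psi_{i,s}=P_{t-s}\mathcal R_\epsilon\psi_i\le\Psi_s:=P_{t-s}\mathcal R_\epsilon1_{\{\vartheta>1/2\}} .$$
Let $\chi$ be a cutoff function of $\vartheta$ that is $0$ where $\vartheta\le\frac18$ and $1$ where $\vartheta\ge\frac14$. The operator $P_{t-s}\mathcal R_\epsilon$ has a symmetric Markov kernel. Therefore (3.1) gives
$$\int(1-\chi)\Psi_s\le32\int\vartheta\,(1-P_{t-s}\mathcal R_\epsilon)\vartheta\le C\kappa\,(t-s+\epsilon).\tag{5.3}$$
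By Lemma 5.1, $(t-s)|\nabla\psi_{i,s}|^2\le\Psi_s$ up to an error tending to zero in $L^1$.

Fix $i$ and $s$, and write $K=K_i(s)$, $w=\log K$, and $\psi=\psi_{i,s}$. By Lemma 5.1, there are sets $G$ on which $\nabla K$ and $\nabla\psi$ are bounded and such that
$$\int_{N\setminus G}\big(1+|\nabla K|^2+|\nabla\psi|^2\big)\to0 .$$
So $w$ and $\psi K$ are tame, with $\sharp=1_G\Delta$. In the integrand of $B(w,\psi K)$, the terms of degree greater than two in the gradients cancel, leaving
$$1_G\Big(\tfrac12(K\Delta\psi-\psi\Delta K)|\nabla w|^2+\psi\frac{(\Delta K)^2}K+\Delta K\,\langle\nabla\psi,\nabla w\rangle\Big).$$
Without the factor $1_G$, this integrates to $\int\psi K\,\Gamma_2(w)$. Hence that integral is bounded uniformly in $s$ and $j$, and equals $B(w,\psi K)+o(1)$.

Put $\Theta_i(s)=-s^2K\Delta w-\frac n2sK$. We have $(\partial_s-\Delta)(K\Delta w)=2K\,\Gamma_2(w)$. Proposition 4.3 with $\alpha=-\chi/(2s)$ gives
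$$\begin{aligned}\frac d{ds}\int\psi\,\Theta_i&=\int\psi K\Big(-2s\Delta w-\frac n2-2s^2\Gamma_2(w)\Big)\\&\le\int\psi K\Big(-2s(1-\chi)\Delta w+2s\chi\langle\nabla\phi,\nabla w\rangle+2\kappa s^2|\nabla w|^2\Big)+o(1).\end{aligned}$$
For the first term, integration by parts gives
$$-\int\psi(1-\chi)K\Delta w=\int(1-\chi)\Big(\psi\frac{|\nabla K|^2}K+\langle\nabla\psi,\nabla K\rangle\Big)-\int\psi\langle\nabla\chi,\nabla K\rangle .$$
Sum over $i$ and use (3.1), (5.2), and (5.3). We obtain
$$\frac d{ds}\sum_i\int\psi_{i,s}\Theta_i\le C\Big(\kappa t+\sqrt{\kappa s}\,\big(1+\sqrt{\epsilon/(t-s)}\,\big)\Big)+o(1),$$
with $C=C(n)$. Since $\Theta_i(0)=0$, Fatou's lemma yields
$$\sum_i\int\psi_i\,\mathcal R_\epsilon\Theta_i(t)\le C\sqrt\kappa\,t^{3/2}+o(1).$$
The sequences $\Theta_i(t)$ are approximable. Apply (5.1), take the supremum over the $\psi_i$, and divide by $t^2$. ∎

We now select one solution that starts close to a Euclidean Gaussian. From here on, all measures are displayed.

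**Proposition 5.3.** *Let $\lambda\in(\frac12,1)$ and $T\ge1$. For $\kappa$ small in terms of $n,\lambda,T$, there are*

- *a time $t_0\in(0,\kappa]$ and a pair $(h,m)=(h_j,m_j)$;*
- *a positive solution $K$ of $\partial_tK=\Delta K$;*
- *a smooth $\zeta:N\to[0,1]$ supported in $\{\vartheta\ge\lambda\}$;*
- *a $g$-normal coordinate ball on which $dV$ is within a factor $1\pm\kappa$ of $dx$;*

*with the following property. Let $d\nu=\zeta\,dV$. Let $\Gamma=(4\pi t_0)^{-n/2}e^{-|x|^2/4t_0}$ on that ball, and $\Gamma=0$ elsewhere. Put*
$$e(t)=\int K\Big(-\Delta\log K-\frac n{2t}\Big)_+d\nu+\int\big(K+|\nabla K|\big)\big(|d\zeta|+\zeta|d\log\rho|\big)\,dV .$$
*Then*
$$\int_{t_0}^{T+1}e\,dt+\int|K(t_0)-\Gamma|\,d\nu+\int(1-\zeta)\Gamma\,dV+\Big|1-\int\Gamma\,dV\Big|\le C(n,\lambda,T)\sqrt\kappa .\tag{5.4}$$

*Proof.* Let $k_t(x,x')$ be the heat kernel of $(N,g)$. By its short-time expansion, we can choose $t_0\le\kappa$ so that, with $t_*=\kappa t_0$:

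- $\int\big(\sqrt t\,|d_xk_t|_g+t\,|\Delta_gk_t|\big)\,dV(x')\le C(n)$ for $t\le2t_0$;
- each $k_{t_0+t_*}(\cdot,x')$ is within $C(n)\kappa$ in $L^1(dV)$ of a function $\Gamma$ as in the statement, centered at $x'$.

Partition $N$ into finitely many cells $C_i$ of volumes $\pi_i>0$. Take them so small that $k_{t_0+t_*}(x,\cdot)$ varies by a factor of at most $1+\kappa$ on each cell, for every $x$. Put
$$k_i(t)=\int_{C_i}k_{t+t_*}(\cdot,x')\,dV(x'),\qquad p_i=k_i(0),\qquad K_i=P_tp_i .$$
These choices of $t_0$ and $p_i$ do not depend on $j$.

*Step 1: the two flows are close at time $t_0$.* For $|\psi_i|\le1$ and $\psi_{i,s}=P_{t_0-s}\psi_i$,
$$\int\psi_i\,(k_i-K_i)(t_0)\,dm=\int_0^{t_0}\!\!\int\big(\langle d\psi_{i,s},dk_i\rangle_h+\psi_{i,s}\Delta_gk_i\big)\,dm\,ds .$$
Since $\vartheta^2h\le g\le h$, covectors satisfy
$$\big|\langle\alpha,\alpha'\rangle_h-\vartheta^2\langle\alpha,\alpha'\rangle_g\big|\le(1-\vartheta^2)\,|\alpha|_h|\alpha'|_g,\qquad\vartheta|\alpha|_g\le|\alpha|_h .$$
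Make this replacement and integrate by parts with respect to $g$. The inner integral is then at most
$$\int\Big((1-\vartheta^2)\big(|d\psi_{i,s}|\,|dk_i|_g+|\Delta_gk_i|\big)+|dk_i|_g\big(2|d\vartheta|+|d\log\rho|\big)\Big)dm .$$
Sum over $i$, and use Lemma 5.1, (3.1), and Fatou's lemma. This gives
$$\limsup_j\sum_i\int|K_i-k_i|(t_0)\,dm\le C\int_0^{t_0}\Big(\frac\kappa{\sqrt{(t_0-s)s}}+\frac\kappa{s+t_*}+\sqrt{\frac\kappa s}\,\Big)ds\le C\sqrt\kappa .\tag{5.5}$$

*Step 2: the density is almost constant near a typical cell.* Write $k_i=k_i(t_0)$. The function $\Xi=\vartheta^2\sqrt\rho$ satisfies
$$\int\big(|d\Xi|_g^2+(\sqrt\rho-\Xi)^2\big)\,dV\le C\kappa,$$
by (3.1). Let $\sqrt{\rho_i}$ be its mean over $C_i$. By Jensen's inequality,
$$\sum_i\int k_i(\Xi-\sqrt{\rho_i})^2dV\le2\iint k_{t_0+t_*}(x,x')\big(\Xi(x)-\Xi(x')\big)^2\,dV\,dV\le8t_0\int|d\Xi|_g^2\,dV .$$
Therefore
$$\sum_i\int k_i(\sqrt\rho-\sqrt{\rho_i})^2dV\le C\kappa,\qquad\text{and hence}\qquad\sum_i\pi_i\rho_i\ge\tfrac12 .\tag{5.6}$$

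*Step 3: choice of a cell.* Discard the indices with $\rho_i=0$. Let $\zeta_i=\chi_1(\vartheta)\,\chi_2(\log(\rho/\rho_i))$. Here $\chi_1$ and $\chi_2$ are cutoffs: $\chi_1=0$ on $[0,\lambda]$ and $\chi_1=1$ near $1$, while $\chi_2$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$.

On the support of $\zeta_i$, the measures $\rho_i\,dV$ and $dm$ are comparable. Everywhere,
$$\rho_i(1-\zeta_i)\le C(\sqrt\rho-\sqrt{\rho_i})^2+C\rho\,(1-\vartheta).$$
Define $e_i(t)$ from $K_i$ and $\zeta_i$ as in the statement. Proposition 5.2, (5.2), and (3.1) give
$$\limsup_j\sum_i\rho_ie_i(t)\le C\sqrt\kappa\,(1+t^{-1/2}).$$
These sums are bounded uniformly in $j$ on $[t_0,T+1]$. By Fatou's lemma, (5.5), and (5.6), for large $j$,
$$\sum_i\rho_i\Big(\int_{t_0}^{T+1}e_i\,dt+\int\zeta_i|K_i(t_0)-k_i|\,dV+\int(1-\zeta_i)k_i\,dV\Big)\le C\sqrt\kappa\sum_i\rho_i\pi_i .$$
For some $i$, the bracket is thus at most $C\sqrt\kappa\,\pi_i$. Take $K=K_i/\pi_i$, $\zeta=\zeta_i$, and $\Gamma$ centered at a point of $C_i$. ∎

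## 6. Regions of small perimeter

*Proof of Theorem 1.1.* It suffices to treat small $\delta$ and to prove the theorem with $C(n)\delta$ in place of $\delta$. Put $\lambda=1-\delta$. We will choose, in this order, large numbers $T$ and $B$, a small time $t_1$, and finally $\kappa\le t_1$. All four depend only on $n$ and $\delta$. We write $o_\kappa(1)$ for a quantity that tends to zero with $\kappa$, at a rate depending only on the earlier choices.

For $\varepsilon$ small in terms of $\kappa$, we have $R_g\ge-\kappa^2$ on $U$, and Lemma 2.2 shows that $(\ast)$ holds. Take $K$, $\zeta$, $\nu$, and $e$ from Proposition 5.3. On the support of $\zeta$, which lies in $U$, covectors satisfy $|\cdot|_g\le\lambda^{-1}|\cdot|_h$.

*Step 1: volume comparison.* Write $d\nu=(\zeta/\rho)\,dm$. When we integrate by parts, derivatives of the factor $\zeta/\rho$ produce errors controlled by $e(t)$. The same is true for the factor $\zeta(1-\zeta)/\rho$. Together with (5.4), this gives, on $[t_0,T+1]$,
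$$\int K\,d\nu=1+o_\kappa(1),\qquad\int(1-\zeta)K\,d\nu=o_\kappa(1),\qquad\int\frac{|\nabla K|^2}K\,d\nu\le\frac n{2t}\int K\,d\nu+e(t).\tag{6.1}$$

Put $\tau=(4\pi t)^{n/2}$ and $w=\log(\tau K)$. For $c\in\mathbb R$, let
$$\Phi=\frac{e^{w+c}}{1+e^{w+c}},\qquad V(t,c)=\int\Phi\,d\nu .$$
Then $V_c=\int\Phi(1-\Phi)\,d\nu$ and $\Phi\le e^c\tau K$. With $\Pi=\Delta w+n/2t$, we have $\partial_tw=\Pi+|\nabla w|^2$. Up to errors controlled by $e^c\tau$ times the second summand of $e(t)$,
$$\int\Phi(1-\Phi)|\nabla w|^2d\nu=\frac n{2t}V-\int\Phi\,\Pi\,d\nu,\qquad V_t=\frac n{2t}V-\int\Phi^2\,\Pi\,d\nu .$$
Therefore
$$\max\Big(V_t,\ \int\Phi(1-\Phi)|\nabla w|^2d\nu\Big)\le\frac n{2t}V+e^c\tau\,e(t).\tag{6.2}$$

In particular, $\partial_t(V/\tau)\le e^ce(t)$. As a function of $K$, the quotient $\Phi/\tau$ has Lipschitz constant $e^c$. Comparing with $\Gamma$ at time $t_0$, we obtain from (5.4) the Bishop-type inequality
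$$V(t,c)\le(4t)^{n/2}\int_{\mathbb R^n}\frac{dx}{1+e^{|x|^2-c}}+C\tau e^c\sqrt\kappa .\tag{6.3}$$

Choose $T'\in[T,T+1]$ with $e(T')=o_\kappa(1)$. We distinguish two cases.

*Step 2: the case $V(T',0)\le\lambda^n\omega$.* We work at time $T'$, with $c=0$. Let $\ell=1/(4\omega)$, and require that $(4\pi T)^{n/2}\ell\ge1/\delta$. Then $\Phi\ge\lambda$ on $\{K>\ell\}$, and $\min(K,\ell)\le2\ell\Phi$ everywhere. Hence
$$\nu\{K>\ell\}\le\lambda^{n-1}\omega,\qquad\int\min(K,\ell)\,d\nu\le\tfrac12 .$$
Let $G=(\zeta K-\ell)_+$. By (6.1), for small $\kappa$,
$$|\{G>0\}|\le\nu\{K>\ell\}+\ell^{-1}\!\int(1-\zeta)K\,d\nu<\omega,$$
$$\int G\,dV\ge\int\big(K-\min(K,\ell)-(1-\zeta)K\big)\,d\nu\ge\tfrac13,\qquad\int|dG|_g\,dV\le C(n)\,T^{-1/2}.$$
Fix $T$ so large that $3C(n)T^{-1/2}<\delta$. By the coarea formula and Sard's theorem, a superlevel set of $G$ satisfies alternative (ii).

*Step 3: the case $V(T',0)>\lambda^n\omega$.* Fix $B$ so that $n/(\lambda^3\sqrt B)\le\delta^2$, and put
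$$\gamma(t)=B(T'-t)+\frac{\lambda^6}{4t},\qquad v(t)=V(t,\gamma(t)).$$
Then $v(T')>\lambda^n\omega$. For $c=\gamma(t)$, the first term on the right of (6.3) tends to $\lambda^{3n}\omega$ as $t\to0$, uniformly in $T'$. We can therefore fix $t_1$ so that $v(t_1)<\lambda^{2n}\omega$ for all small $\kappa$.

Let $\mathcal I\subset[t_1,T']$ be an interval on which $v$ passes from $\lambda^{2n}\omega$ to $\lambda^n\omega$ while staying between these values. Since $v'=V_t-|\gamma'|V_c$, (6.2) and (5.4) give
$$\int_{\mathcal I}\Big(|\gamma'|V_c-\frac{nv}{2t}+\kappa^{-1/4}e(t)\Big)dt\le-(\lambda^n-\lambda^{2n})\,\omega+o_\kappa(1)<0 .$$
At some $t\in\mathcal I$, consequently,
$$V_c\le\frac{nv}{2t|\gamma'|},\qquad e(t)=o_\kappa(1).$$

Let $G=\zeta\Phi$ at this time, with $c=\gamma(t)$. Note that $|\gamma'|=B+\lambda^6/4t^2\ge\sqrt B\lambda^3/t$. Thus $V_c\le\delta^2\omega/2$, and by (6.1),
$$\int G(1-G)\,dV\le V_c+\int(1-\zeta)\Phi\,d\nu\le\delta^2\omega .$$
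For $\ell\in(\delta,1-\delta)$ we have $|1_{\{G>\ell\}}-G|\le G(1-G)/\delta$. Each of these superlevel sets therefore has volume within $\delta\omega$ of $v$, and hence between $(\lambda^{2n}-\delta)\omega$ and $\omega$.

By the Cauchy–Schwarz inequality and (6.2),
$$\int|dG|_g\,dV\le\lambda^{-1}\Big(V_c\,\frac{nv}{2t}\Big)^{1/2}+o_\kappa(1)\le\frac{nv}{2t\lambda\sqrt{|\gamma'|}}+o_\kappa(1)\le\lambda^{-4}n\omega+o_\kappa(1).$$
By the coarea formula, some regular value $\ell\in(\delta,1-\delta)$ gives a domain $\{G>\ell\}$ of perimeter at most $(1+C\delta)\,n\omega$. This is alternative (i). ∎

*Proof of Corollary 1.2.* For (a), apply Theorem 1.1 with $\omega r^n=v$ and let $\delta\to0$.

For (b), note first that there are compact sets of arbitrarily large width outside any ball $D$. Otherwise, given a compact $A$, we could cover the part of $A$ outside $D$ by sets of uniformly bounded diameter, with multiplicity at most $n$. Merging $A\cap\overline D$ with the members that meet $\partial D$ would then bound $\mathrm w(A)$ independently of $A$. Hence the domains of Theorem 1.1 can be placed outside any given compact set.

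Since $\mathsf h(v)>0$, alternative (ii) is impossible at any fixed volume at most $v$ once the tolerance is small enough. Reserve a small geodesic ball whose concentric sub-balls have perimeter at most twice the Euclidean value for their volume. Choose a domain away from it with volume in $[(1-\delta)v,v]$ and perimeter at most $(1+\delta)I_0(v)$.

While a volume $v'\le\delta v$ is still missing, add a distant domain of volume in $[v'/2,v']$ and perimeter at most $2I_0(v')$. After finitely many steps, a sub-ball of the reserved ball supplies the remainder exactly. The union has volume $v$ and perimeter at most $(1+\delta)I_0(v)+C\,I_0(\delta v)$. Let $\delta\to0$.

For (c), we follow an observation of J. Jauregui, D. Lee, and R. Unger [13]. Given a domain $D$, the preceding construction provides a disjoint domain of volume $\omega r^n$ and perimeter at most $n\omega r^{n-1}+1$, for any $r$. For large $r$, the union has $\varrho\le r+C_Dr^{2-n}$. The quotient that defines $m_{\rm iso}$ is decreasing in $\varrho$, so it is at least $-C_D/r$. Iterating, we obtain an exhaustion along which its upper limit is non-negative. ∎

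## Appendix A. Stretching along a gradient

We prove Lemma 2.1; compare the graph comparison lemma of [18]. On $\{X\ne0\}$, write
$$k=|X|,\qquad e=X/k,\qquad l=\sqrt{1-k^2}.$$
Locally, $h=v^2df^2+\gamma_f$. Let $\mathrm{II}$ be the second fundamental form of the level sets of $f$, and let $\nabla^\top$ denote differentiation along them. The Gauss equation and the variation formula for mean curvature give
$$S(h,m)=R_\gamma+2\Delta_\gamma\tilde\phi-|\nabla^\top\tilde\phi|^2-|\nabla^\top\log v|^2-|\mathrm{II}|^2-(\operatorname{div}e)^2-2e(\operatorname{div}e),$$
where $\tilde\phi=\phi-\log v$.

Passing to $h_X$ with $m$ fixed replaces $v$, $e$, $\mathrm{II}$ by $v/l$, $le$, $l\,\mathrm{II}$. It leaves $\gamma$, $\tilde\phi$, and the operator $\operatorname{div}$ unchanged. Put $\mathcal D(Y)=(\operatorname{div}Y)^2+2Y(\operatorname{div}Y)$. From $k^2+l^2=1$ we get
$$\mathcal D(e)-\mathcal D(le)=\mathcal D(ke)+(ek)^2/l^2 .$$
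Also $\nabla_ee=-\nabla^\top\log v$ and
$$\operatorname{tr}(\nabla X)^2=k^2|\mathrm{II}|^2+(ek)^2+2k\langle\nabla_ee,\nabla k\rangle .$$
Hence $S(h_X,m)-S(h,m)=\operatorname{tr}(\nabla X)^2+\mathcal D(X)+E(X)$, where
$$E(X)=\frac{k^2}{l^2}\big((ek)^2+2k\langle\nabla_ee,\nabla k\rangle\big)-\frac{k^2}{l^4}|\nabla^\top k|^2 .$$
We have $|E(X)|\le C|X|^2|\nabla X|^2$. So the identity extends to $\{X=0\}$, by continuity on the boundary of that set and trivially in its interior. Since $\int\mathcal D(X)\,dm=-\int(\operatorname{div}X)^2dm$, the first assertion follows.

If $X=c\nabla f/W$ and $s=|\nabla f|$, then $\nabla_ee=\nabla^\top s/s$ and $dk=cW^{-3}ds$. Thus $\langle\nabla_ee,\nabla k\rangle\ge0$, and
$$\operatorname{tr}(\nabla X)^2=c^2\Big(\frac{s^2|\mathrm{II}|^2}{W^2}+\frac{(es)^2}{W^6}+\frac{2|\nabla^\top s|^2}{W^4}\Big)\ge c^2W^{-6}|\nabla^2f|^2\ge|\nabla k|^2 .$$
This proves the remaining assertions. ∎

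## Appendix B. Width of regions with positive weighted scalar curvature

We use the following result.

**Theorem B.1** ([18, Theorem 1.1]). *Let $\Sigma$ be a connected complete Riemannian manifold of dimension $d\ge4$ on which $-4\Delta+R\ge\sigma>0$ as quadratic forms. Then $\Sigma$ has a continuous map to a simplicial complex of dimension at most $d-2$ whose fibers have diameter at most $C(d)/\sqrt\sigma$.*

*Proof of Lemma 2.2.* Suppose that $(\ast)$ fails for $h$. If $u$ is a positive first eigenfunction of $-4\Delta_h+R_h+Q$, then $m=u^2dV_h$ satisfies $S(h,m)\ge\kappa^2-Q$. Choose a compact smooth region $D\subset U$ that contains $A$ and near which $Q=0$.

We close up $D\times S^1$ in the manner of M. Gromov and H. B. Lawson [10]. In the half-plane $\{(x,y):y\ge0\}$, fix a smooth convex curve. It begins as the ray $\{x\le0,\ y=1\}$ and ends in a circular arc that meets the axis orthogonally. Write its outer normal as $(\sin\alpha,\cos\alpha)$. We arrange that its curvature is at least $c\sin\alpha$ for some $c>0$.

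Let $\Sigma\subset N\times\mathbb R^2$ consist of $D\times\{|z|=\epsilon\}$ together with the points $(p,z)$, $p\notin D$, for which $\epsilon^{-1}(\operatorname{dist}_h(p,D),|z|)$ lies on this curve. For small $\epsilon$, it is a smooth closed hypersurface that projects into $U\cap\{Q=0\}$.

Two of its principal curvatures satisfy $k_1\ge c/\epsilon$ and $k_2\ge c\sin\alpha/\epsilon$. The others are $O(\sin\alpha)$. Give $\Sigma$ the restricted weight $\phi$, and let $\mathbf n$ be its normal. The Gauss equation gives
$$\begin{aligned}S_\Sigma&=S-2(\operatorname{Ric}+\nabla^2\phi)(\mathbf n,\mathbf n)+(H-\mathbf n\phi)^2-|\mathrm{II}|^2\\&\ge\kappa^2+2k_1k_2-C\sin\alpha\,(k_1+k_2+1).\end{aligned}$$
For small $\epsilon$, this is at least $\kappa^2$. By (2.1), $-4\Delta_\Sigma+R_\Sigma\ge\kappa^2$.

Apply Theorem B.1 with $d=n+1$ to each component of $\Sigma$, and restrict the resulting maps to a copy of $A$ in $D\times\{|z|=\epsilon\}$. The projection $\Sigma\to(U,g)$ does not increase lengths. We obtain a map from $A$ to a complex of dimension at most $n-1$ whose fibers have diameter at most $C(n)/\kappa$ in $M$. Pulling back a sufficiently fine cover of multiplicity at most $n$ proves the lemma. ∎

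If $M$ is closed, $A=M$, and $n\ge4$, then Theorem B.1 applies directly to $(M,h)$. In that case Theorem 1.1 holds with the Urysohn $(n-2)$-width in place of $\mathrm w$.

## References

[1] G. Antonelli, M. Fogagnolo, S. Nardulli, M. Pozzetta, *Positive mass and isoperimetry for continuous metrics with nonnegative scalar curvature*, arXiv:2403.15972.

[2] D. Bakry, I. Gentil, M. Ledoux, *Analysis and geometry of Markov diffusion operators*, Springer, 2014.

[3] L. Benatti, M. Fogagnolo, *Isoperimetric sets in nonnegative scalar curvature and their role through various concepts of mass*, arXiv:2305.03643.

[4] H. Bray, *The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature*, thesis, Stanford University, 1997.

[5] O. Chodosh, M. Eichmair, Y. Shi, H. Yu, *Isoperimetry, scalar curvature, and mass in asymptotically flat Riemannian 3-manifolds*, Comm. Pure Appl. Math. 74 (2021).

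[7] M. Eichmair, J. Metzger, *Large isoperimetric surfaces in initial data sets*, J. Differential Geom. 94 (2013).

[9] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983).

[10] M. Gromov, H. B. Lawson, *The classification of simply connected manifolds of positive scalar curvature*, Ann. of Math. 111 (1980).

[11] G. Huisken, *An isoperimetric concept for mass and quasilocal mass*, Oberwolfach Rep. 3 (2006).

[12] G. Huisken, T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).

[13] J. Jauregui, D. Lee, R. Unger, *A note on Huisken's isoperimetric mass*, Lett. Math. Phys. 114 (2024).

[14] B. Kong, X. Zhu, *Positive scalar curvature and volume growth*, arXiv:2608.14438.

[15] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

[16] F. Morgan, D. Johnson, *Some sharp isoperimetric theorems for Riemannian manifolds*, Indiana Univ. Math. J. 49 (2000).

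[17] OpenAI, *Positive scalar curvature and uniform codimension-two width*, preprint, September 2026, github.com/openai/math.

[18] OpenAI, *Spectral scalar curvature and uniform Urysohn width*, preprint, October 2026, github.com/openai/math.

[19] OpenAI, *An integral scalar curvature bound for real simplicial volume*, preprint, October 2026, github.com/openai/math.

[21] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[22] O. Rothaus, *Logarithmic Sobolev inequalities and the spectrum of Schrödinger operators*, J. Funct. Anal. 42 (1981).

[23] R. Schoen, S.-T. Yau, *Proof of the positive mass theorem. II*, Comm. Math. Phys. 79 (1981).

[24] Y. Shi, *The isoperimetric inequality on asymptotically flat manifolds with nonnegative scalar curvature*, arXiv:1503.02350.

[25] K. Xu, *Isoperimetry and the properness of weak inverse mean curvature flow*, Calc. Var. Partial Differential Equations 63 (2024).

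[26] H. Yu, *Isoperimetry for asymptotically flat $n$-manifolds with positive mass*, arXiv:2612.33096.
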